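# Ergodic Actions of the Automorphism Group of an Infinite Measure Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The group of measure-preserving transformations of an infinite measure space $X$ acts on the powers of $X$, on Poisson processes and on Gaussian white noises. We show that these ingredients account for all of its ergodic nonsingular actions. Each such action preserves a $\sigma$-finite measure in the given class, and is a factor of $X^k\times\Omega$ for a unique $k\ge0$. Here $\Omega$ is one explicit probability-preserving action, obtained by iterating the Poisson and Gaussian constructions. As an application, we represent processes with jointly exchangeable increments in any number of parameters, assuming only continuity in probability.

## 1 Introduction

The group $G=\mathrm{Aut}(X,\lambda)$, where $X=[0,\infty)$ and $\lambda$ is Lebesgue measure, is the ambient group of infinite ergodic theory. It is also a basic example in infinite-dimensional representation theory (Neretin, 1996), and the symmetry group of exchangeability in continuous parameters (Kallenberg, 2005). Its familiar actions are those on $X^k$, the Poisson suspensions and the Gaussian actions. See Avraham-Re'em and Roy (2024) and Hoareau and Le Maître (2024) for recent work on Poisson and infinite measure-preserving actions of Polish groups.

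Much is known about the discrete counterpart of $G$, the full symmetric group of a countable set. Its probability-preserving actions are governed by the theorem of Aldous (1981) and Hoover (1979). Nessonov (2020) proved that its nonsingular actions have equivalent invariant measures, and Tsankov (2024) extended this to all non-archimedean Roelcke precompact Polish groups. Those proofs use open subgroups, and $G$ has no proper ones.

For $G$ itself, the unitary representations are known (Neretin, 1992, 1996). Invariant laws have been described for several kinds of random object:

- processes with one parameter (Bühlmann, 1960);
- random measures in the plane (Kallenberg, 1990);
- sheets with continuous paths in any dimension (Kallenberg, 1995).

To our knowledge, the description of all actions of $G$ has remained open, even in the probability-preserving case.

We give this description. We construct an ergodic probability-preserving action $(\Omega,\mathbb P)$ and prove that the ergodic nonsingular actions of $G$ are, after a change of measure within the given class, exactly the factors of
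$$(X^k\times\Omega,\ \lambda^k\otimes\mathbb P),\qquad k=0,1,2,\dots \tag{1}$$
In particular, $G$ has no ergodic action of type III.

Section 2 defines $\Omega$ and gives a Hoeffding-type decomposition of an arbitrary representation of $G$. The decomposition is a form of Neretin's classification, which we reprove because we need its explicit formulas. The thinning argument used there is familiar from the theory of noises (Tsirelson, 2004).

Section 3 reduces nonsingular actions to probability-preserving ones. As in Tsankov (2024), the invariant measure is assembled from a nonnegative vector that is minimal in a suitable sense. In the absence of open subgroups, we use a group of positive operators to find this vector. We then show that $X^k$ splits off as a direct factor.

Section 4 treats probability-preserving actions. The conditional independence argument of Aldous (1981), in the form of Kallenberg (2005, Lemma 1.3), organizes such an action into layers of conditionally independent noise. The main additional step shows that an equivariant random measure can be singular only along points that have already been generated. Each layer is therefore a sum of Lévy noises and fixed atoms, which the next level of $\Omega$ can simulate.

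Section 5 gives the application to exchangeable increments, and Section 6 concludes. Proofs are in the appendix.

### 1.1 Notation

A *cell* of level $n\geq0$ is an interval $[i2^{-n},(i+1)2^{-n})\subset X$. A *dyadic box* is a product of half-open intervals with dyadic endpoints. A *proper cube* of level $n$ in $X^k$ is a product of $k$ distinct level-$n$ cells, called its sides.

The proper cubes cover the set $X^{(k)}$ of tuples with distinct entries, and their indicators span a dense subspace of $L^2(X^k)$. Two proper cubes are *equivalent* if they differ by a coordinate permutation $\sigma\in\mathfrak S_k$. The space $X^0$ is a point.

The group $G$ is Polish for the topology in which $g_i\to g$ means $\lambda(g_iA\triangle gA)\to0$ whenever $\lambda(A)<\infty$. We use the following subgroups:

- $G_A$ fixes the set $A$ pointwise;
- $K_n$ preserves every level-$n$ cell;
- $\Gamma$ consists of the maps that permute finitely many cells of some level by translations.

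For $h\in\Gamma$, let $|h|$ be the measure of its support. The group $\Gamma$ is countable and dense, so any continuous homomorphism from $\Gamma$ to a Polish group extends to $G$.

Hilbert spaces are real and separable. We identify sets with their indicators and ignore null sets.

## 2 Setup

The word *action* has the following meaning throughout.

**Assumption 2.1 (Action).** $(Y,m)$ is a nonzero standard $\sigma$-finite measure space, with a homomorphism from $G$ to its group of nonsingular transformations modulo null sets. The Koopman representation $gf=(dg_*m/dm)^{1/2}f\circ g^{-1}$ on $L^2(Y,m)$ is strongly continuous.

Only the countable group $\Gamma$ will be made to act pointwise. A map is *equivariant* if it commutes with $\Gamma$ almost everywhere. A *factor map* between measure-preserving actions is an equivariant measure-preserving map. By continuity it commutes with every $g\in G$. Ergodicity can likewise be tested on $\Gamma$.

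**Definition 2.1 (Poisson–Gaussian tower).** Put $V_0=X$ and $\eta_0=\lambda$. For $r\ge1$, set
$$D_r=(V_{r-1})^r\times\mathbb R_+,\qquad \nu_r=\eta_{r-1}^{\otimes r}\otimes dt .$$
Conditionally on the earlier levels, let $\Pi_r$ be a Poisson process with intensity $\nu_r$, and let $W_r$ be an independent Gaussian white noise with control measure $\nu_r$. Then put
$$V_r=V_{r-1}\sqcup D_r,\qquad \eta_r=\eta_{r-1}+\Pi_r .$$

Each $D_r$ is a finite disjoint union of orthants. Coordinates that come from $V_0$ are called *locations*, and the others are called *marks*. By induction, $\eta_r$ has all moments finite on bounded sets.

Let $(\Omega,\mathbb P)$ be the law of the values of all $\Pi_r$ and $W_r$ on dyadic boxes. The group $\Gamma$ acts on the locations and preserves this law. We write $\Theta_r\subset X$ for the countable set of locations occurring in $\Pi_1,\dots,\Pi_r$.

For example, a point of $\Pi_2$ joins two points of $\Pi_1$, joins one such point to a new location, or consists of two new locations. These are the three types of edge in Kallenberg's planar theorem and in the sparse random graphs of Veitch and Roy (2015).

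**Lemma 2.1 (Continuity).** Let $Z_1,Z_2,\dots$ be random finitely additive functions on the dyadic boxes of $X^{d_1},X^{d_2},\dots$, with $\Gamma$-invariant joint law. Suppose $Z_j(B)\to0$ in probability whenever $B$ stays in a bounded set and its volume tends to zero. Then the action of $\Gamma$ on this law extends to an action of $G$. In particular, $G$ acts on $\Omega$.

### 2.1 Hoeffding-type decomposition and rank

Let $\mathcal H$ be a continuous orthogonal representation of $G$, and let $E_A$ be the projection onto the $G_A$-fixed vectors. For a finite set $S$ of level-$n$ cells, write $E_S=E_{\cup S}$ and define
$$P_S=\sum_{T\subseteq S}(-1)^{|S\setminus T|}E_T,\qquad Q_n^k=\sum_{|S|\le k}P_S .$$

**Lemma 2.2 (Decomposition).**

(i) At each level, the $P_S$ are mutually orthogonal projections with sum $1$. For $l\ge n$, $P_S$ is the sum of the $P_{S'}$ over the sets $S'$ of level-$l$ cells whose level-$n$ ancestors form exactly $S$.

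(ii) As $n\to\infty$, $Q_n^k$ decreases to a projection $Q^k$ that commutes with $G$. Moreover, $Q^k\uparrow1$.

Let $\mathcal H_k$ be the range of $Q^k-Q^{k-1}$, where $Q^{-1}=0$. Call $v\in\mathcal H_k$ *elementary of degree $k$ and level $n$* if it is $K_n$-fixed and $P_Sv=v$ for some set $S$ of $k$ level-$n$ cells.

(iii) Elementary vectors of degree $k$ span a dense subspace of $\mathcal H_k$.

(iv) Each such $v\ne0$ lies in the range of a bounded intertwiner $\xi:L^2(X^k)\to\mathcal H$ with the following properties. For proper cubes $C$ of level at least $n$, the vector $\xi(C)$ has the form $gE_Av$, and $\|\xi(C)\|^2=c\lambda^k(C)$ for a constant $c>0$. Inequivalent cubes of the same such level have orthogonal images.

The *rank* of an action is the least $k$ for which $Q^k\neq0$ in its Koopman representation.

## 3 Invariant measure results

**Theorem 3.1 (Invariant measure).** Let $(Y,m)$ be an ergodic action of rank $k$. There is an invariant $\sigma$-finite measure $m'$ equivalent to $m$. There is also a measure $\widetilde m$ on $Y\times X^k$, with marginals $m'$ and $\lambda^k$, for which the diagonal action of $\Gamma$ extends to a measure-preserving action of $G$.

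Thus $Y$ is a factor of an extension of $X^k$ by probability spaces. The next theorem shows that every such extension is a product.

**Theorem 3.2 (Splitting).** A measure-preserving action that has $(X^k,\lambda^k)$ as a factor is isomorphic to $X^k\times Y_0$ for some probability-preserving action $Y_0$.

## 4 Universality results

### 4.1 Conditional independence

Let $Y$ be a probability-preserving action. By Lemma 2.2, there are countably many bounded intertwiners $\xi_j:L^2(X^{k_j})\to L^2(Y)$ whose ranges span a dense subspace. Their values on proper cubes generate the $\sigma$-algebra of $Y$, so their joint law determines the action.

Let $X'$ be a second copy of $X$, and transport the $\xi_j$ to $\overline X=X\sqcup X'$ by a measure isomorphism. Their joint law is invariant under every measure-preserving injection, because on a set of finite measure such a map agrees with an automorphism. In particular, their restriction to $X$ has the original law.

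For $r\ge0$, consider the countably many maps
$$L^2(X^r)\ni\varphi\longmapsto\xi_j\big(\sigma(\varphi\otimes B)\big),$$
where $k_j\ge r$, $\sigma\in\mathfrak S_{k_j}$, and $B$ is a product of $k_j-r$ cells of $X'$. Permuting the $r$ free variables permutes this family.

Multiply these maps by small positive weights, constant on $\mathfrak S_r$-orbits, and collect them into a linear map $\zeta_r:L^2(X^r)\to L^2(Y;\ell^2)$. We can arrange that
$$\mathbb E|\zeta_r(\varphi)|^2\le\|\varphi\|^2,\qquad \zeta_r(\sigma\varphi)=\sigma\zeta_r(\varphi), \tag{2}$$
where $\mathfrak S_r$ acts on $\ell^2$ by permuting coordinates. The restriction of $\xi_j$ to $X$ is a multiple of a coordinate of $\zeta_{k_j}$. Let $\mathcal D_r$ be the $\sigma$-algebra generated by $\zeta_0,\dots,\zeta_r$.

**Lemma 4.1 (Conditional independence).** Let $r\ge1$. The values of $\zeta_r$ on pairwise inequivalent proper cubes of a common level are conditionally independent given $\mathcal D_{r-1}$.

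### 4.2 Equivariant random measures

Let $U$ be uniform on $[0,1]$, independent of the tower and fixed by $G$. Fix $r\ge1$, and write $\omega=(U,(\Pi_l,W_l)_{l<r})$ and $\Theta=\Theta_{r-1}$.

A *flat* is a set
$$F=\{x\in X^{(r)}:\ x_j=p_j\text{ for }j\notin J,\ \ x_j\notin\Theta\text{ for }j\in J\},$$
where $J\subseteq\{1,\dots,r\}$ and the $p_j\in\Theta$ are distinct. The flats form a countable partition of $X^{(r)}$. Let $\lambda_F$ be Lebesgue measure in the free coordinates $j\in J$, or the unit mass if $J=\emptyset$.

**Lemma 4.2 (Rigidity).** Let $\rho=\rho_\omega$ be an equivariant random measure on $X^{(r)}$ with $\mathbb E\rho\le c\lambda^r$ for some constant $c$. Then, almost surely, $\rho=\sum_Fc_F\lambda_F$ for some numbers $c_F=c_F(\omega)\ge0$.

### 4.3 Classification

Applying Lemma 4.2 to the conditional characteristics of $\zeta_r$ gives the probability-preserving case.

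**Theorem 4.1 (Universality of the tower).** Every probability-preserving action of $G$ is a factor of $[0,1]\times\Omega$, where $G$ acts trivially on $[0,1]$.

Together with Section 3, this yields our main result.

**Theorem 4.2 (Classification of ergodic actions).** Each action in (1) is ergodic. Conversely, every ergodic nonsingular action of $G$ has an equivalent invariant $\sigma$-finite measure for which it is a factor of $X^k\times\Omega$. The integer $k$ is unique and equals the rank. The invariant measure is finite if and only if $k=0$.

## 5 Application: exchangeable increments

Let $Z$ be a real process on $X^d$ that vanishes on the coordinate hyperplanes. It has *jointly exchangeable increments* if the joint law of its increments over dyadic boxes is $\Gamma$-invariant.

**Corollary 5.1 (Representation).** Suppose $Z$ is continuous in probability. Then $Z$ has jointly exchangeable increments if and only if those increments have the law of an equivariant measurable function on $[0,1]\times\Omega$.

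The corollary holds for every $d$ and needs no moments, positivity or regularity of paths. It covers processes that mix jumps with Gaussian components, which fall outside the results of Kallenberg (1990, 1995).

## 6 Conclusion

The ergodic nonsingular actions of $\mathrm{Aut}(X,\lambda)$ are the factors of one explicit sequence of actions. As with the Aldous–Hoover representation, different factor maps can produce isomorphic actions, and we have not determined when this happens. The infinite total mass of $\lambda$ is used in Lemmas 2.2 and 4.1, so our proof does not cover the automorphism group of a probability space.

## Appendix: Proofs

### A.1 Preliminary facts

We use three standard results.

**(F1)** In an orthogonal representation, the projection of $v$ onto the fixed vectors of a subgroup is the point of least norm in the closed convex hull of the orbit of $v$.

**(F2)** Suppose a centered square-integrable variable in $\ell^2$ can be written as a finite sum of independent centered terms with arbitrarily small maximal variance. Then it is infinitely divisible, and its characteristic exponent is
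$$-\tfrac12\langle\Sigma\theta,\theta\rangle+\int\big(e^{i\langle\theta,z\rangle}-1-i\langle\theta,z\rangle\big)L(dz).$$
The positive operator $\Sigma$ and the measure $L$ on $\ell^2\setminus\{0\}$ are unique, and the variance is $\operatorname{tr}\Sigma+\int|z|^2dL$ (Parthasarathy, 1967, Chapter VI).

**(F3)** There is a Borel map $q(\vartheta,t)$ that sends a standard exponential variable $t$ to a variable with law $\vartheta$ on $\ell^2$. There is also a Borel map $z(L,t)$ that sends Lebesgue measure on $\mathbb R_+$ to a measure agreeing with $L$ off the origin. Both follow from Kallenberg (2002, Lemma 3.22), applied in the second case to each annulus.

### A.2 Proof of Lemma 2.1

It suffices to show that $Z_j(\gamma B)\to Z_j(B)$ in probability as $\gamma\to1$ in $\Gamma$.

Consider the finite ring generated by the sides of $B$ and their images under $\gamma$. The difference $Z_j(\gamma B)-Z_j(B)$ is a signed sum of boundedly many terms $Z_j(A_1\times\dots\times A_{d_j})$. In each term the $A_i$ are atoms of this ring, and at least one has measure tending to zero. Some element of $\Gamma$ rearranges the atoms into consecutive intervals inside a fixed bounded set. Each term therefore tends to zero in probability.

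For the tower, fix a dyadic box of marks. The measure $\mathbb E\nu_r$ is locally finite and $\Gamma$-invariant. It does not charge a hyperplane on which a location is constant, since such a hyperplane has infinitely many disjoint images within a bounded window. The hypothesis now follows from $\mathbb E\Pi_r(B)=\mathbb EW_r(B)^2=\mathbb E\nu_r(B)$. ∎

### A.3 Proof of Lemma 2.2

Any neighborhood of the identity contains $K_n$ for large $n$. It also contains $G_A$ whenever $\lambda([0,N)\setminus A)<\delta$, for a suitable integer $N$ and some $\delta>0$. By (F1), the corresponding projections move a given vector by as little as we please.

**Part 1: orthogonality.** Let $A,B$ be finite unions of cells, and let $v=E_Bv$. For large $i$, choose $g_i\in G_A$ mapping $B\setminus A$ into $[i,\infty)$.

If $h\in G_{A\cap B}$ has bounded support, then $g_i^{-1}hg_i\in G_B$ for large $i$, so $h$ fixes $g_iv$. Such $h$ are dense in $G_{A\cap B}$. Hence every weak limit point of $g_iv$ is $G_{A\cap B}$-fixed. Since $E_{A\cap B}g_i=E_{A\cap B}$, it follows that $g_iv\to E_{A\cap B}v$ weakly. Applying $E_A=E_Ag_i$ gives
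$$E_AE_B=E_{A\cap B}.$$

Consequently the operators $P_S=E_S\prod_{I\in S}(1-E_{S\setminus\{I\}})$ are mutually orthogonal projections, and $E_S=\sum_{T\subseteq S}P_T$. Their sum is $1$ because $E_{[0,N)}\uparrow1$. The refinement formula follows by Möbius inversion. This proves (i).

**Part 2: finite degree.** By (i), $Q_n^k$ decreases in $n$. It commutes with a given $\gamma\in\Gamma$ for large $n$, so $Q^k$ commutes with $G$.

Fix a unit vector $v$ and $\varepsilon>0$. Choose $N,\delta$ such that $\|E_Av\|^2\ge1-\varepsilon$ whenever $\lambda([0,N)\setminus A)<\delta$. Form a random set $A$ by keeping each level-$n$ cell of $[0,N)$ independently with probability $t<1$, where $(1-t)N\le\varepsilon\delta$. Markov's inequality gives
$$(1-\varepsilon)^2\le\mathbb E\|E_Av\|^2\le\sum_St^{|S|}\|P_Sv\|^2\le\|Q_n^kv\|^2+t^k .$$
Let $n\to\infty$ and then $k\to\infty$ to obtain (ii).

**Part 3: density.** Let $R_n$ project onto the $K_n$-fixed vectors. It commutes with every $Q^k$ and with the level-$n$ projections $P_S$, and $R_n\to1$ strongly. For $w\in\mathcal H_k$, the vectors $R_nP_Sw$ with $|S|=k$ are elementary. Their sum $R_n(Q_n^k-Q_n^{k-1})w$ tends to $w$.

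**Part 4: the intertwiner.** Let $v$ be elementary with $S=\{I_1,\dots,I_k\}$, and put $I=I_1\times\dots\times I_k$. For a level-$l$ subcube $J=J_1\times\dots\times J_k$ of $I$, put $v(J)=E_{J_1\cup\dots\cup J_k}v$.

Since $v=P_Sv=Q_l^kv$, only sets with exactly one cell in each $I_i$ contribute to the level-$l$ decomposition of $v$. Hence
$$v(J)=P_{\{J_1,\dots,J_k\}}v,\qquad v=\sum_Jv(J).$$
Elements of $K_n$ permute these vectors transitively, so $\|v(J)\|^2=c\lambda^k(J)$.

For a proper cube $C$ of level $l$, choose $J$ and $g\in G$ with $gJ_i=C_i$ for all $i$, and set $\xi(C)=gv(J)$. Given another choice $J',g'$, take $h\in K_n$ agreeing with $g'^{-1}g$ on $\bigcup J_i$. Then $gv(J)=g'hv(J)=g'v(J')$, so $\xi$ is well defined.

The function $\xi$ is additive under subdivision and commutes with $\Gamma$. Also, $\xi(C)$ lies in the range of $P_{\{C_1,\dots,C_k\}}$, which gives the stated orthogonality. Thus $\|\xi(\varphi)\|^2\le k!\,c\|\varphi\|^2$ for linear combinations $\varphi$ of proper cubes. So $\xi$ extends to an intertwiner with $\xi(I)=v$. ∎

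### A.4 Proof of Theorem 3.1

Take an elementary vector $v\neq0$ of degree $k$ and level $n$, with $S=\{I_1,\dots,I_k\}$. Put $u=|v|$, which is fixed by $K_n$ and $G_{\cup S}$. We first show that $u$ is elementary. This is clear if $k=0$, so let $k\geq1$.

**Part 1: the degree of $u$.** By (F1), each $E_A$ preserves nonnegativity, so $\|E_Au\|\ge\|E_Av\|$. Form $A$ by keeping each level-$l$ cell of $\bigcup S$ independently with probability $t$. Taking expectations and letting $l\to\infty$ gives
$$\sum_{j\ge k}t^j\|(Q^j-Q^{j-1})u\|^2\ge t^k\|v\|^2 .$$
Terms with $j<k$ are absent by the definition of rank. Divide by $t^k$ and let $t\to0$. Since $\|u\|=\|v\|$, we obtain $u\in\mathcal H_k$.

**Part 2: a group of positive operators.** Let $\mathcal L=\mathcal H_k\cap\operatorname{ran}E_S$. Consider multi-indices $\alpha=(\alpha_1,\dots,\alpha_k)$ of nonnegative integers with sum $k$. For each $\alpha$, sum the level-$l$ projections $P_{S'}$ over those $S'$ that consist of $\alpha_i$ cells in each $I_i$.

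On $\mathcal L$, these sums increase with $l$ to mutually orthogonal projections $P^\alpha$ with sum $1$. Moreover, $P^{(1,\dots,1)}=P_S$ on $\mathcal L$. Define
$$T(t)=\sum_\alpha t^\alpha P^\alpha,\qquad t\in(0,\infty)^k .$$

If every $t_i\le1$, then $T(t)$ is the strong limit on $\mathcal L$ of $\mathbb E E_A$, where $A$ keeps the level-$l$ cells of $I_i$ independently with probability $t_i$. So $T(t)$ preserves nonnegativity. By homogeneity, this holds for all $t$.

Write $\pi=t_1\cdots t_k$. Since $u\pm v\ge0$, we have $T(t)u\ge|T(t)v|=\pi u$. In the same way, $T(1/t)u\ge\pi^{-1}u$. Applying $T(t)$ to the second inequality gives $T(t)u\le\pi u$. Hence $T(t)u=\pi u$ for all $t$, which forces $u=P_Su$.

**Part 3: the measures.** Let $\xi$ be the intertwiner of $u$, scaled so that $c=1$. For proper cubes of level at least $n$ we have $\xi(C)\ge0$. Orthogonality then implies that inequivalent cubes of one level have images with disjoint supports. Thus $\xi(C)^2$ is additive under subdivision. Put
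$$\widetilde m(B\times C)=\int_B\xi(C)^2\,dm .$$

For fixed $B$, this is additive in $C$ and bounded by $\lambda^k(C)$, so it extends to a measure in $C$. A nonnegative bimeasure on standard Borel spaces defines a measure on the product. The resulting $\widetilde m$ is $\Gamma$-invariant and has second marginal $\lambda^k$.

Its first marginal $m'$ has density $\lim_l\sum_C\xi(C)^2$, where $C$ ranges over the proper cubes of level $l$. Suppose $\xi(C)(y)>0$. At each later level, all cubes contributing at $y$ are equivalent to a subcube of $C$. The sum at $y$ is therefore constant from then on, and so $m'$ is $\sigma$-finite.

The measure $m'$ is nonzero and $\Gamma$-invariant, hence equivalent to $m$ by ergodicity. It is $G$-invariant because the transformations preserving it form a closed subgroup. Finally, if $m'(B)<\infty$, then
$$\widetilde m\big(\gamma(B\times C)\triangle(B\times C)\big)\le m'(\gamma B\triangle B)+\lambda^k(\gamma C\triangle C).$$
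The right side tends to zero as $\gamma\to1$, so the diagonal action extends to $G$. ∎

### A.5 Proof of Theorem 3.2

Let $x:Y\to X^k$ be the factor map, with $k\ge1$, and disintegrate $m=\int m_x\,d\lambda^k(x)$ into probability measures. The norm
$$\|f\|_*=\operatorname*{ess\,sup}_x\|f\|_{L^2(m_x)}$$
is $\Gamma$-invariant. Let $\mathcal A$ consist of the bounded functions $\Phi$ such that $\|\Phi\circ h-\Phi\|_*\to0$ as $|h|\to0$. This is a $\Gamma$-invariant algebra containing the constants.

**Part 1: $\mathcal A$ is independent of $x$.** Any proper cube of level $l$ is mapped to any other by some $h\in\Gamma$ with $|h|\le2k2^{-l}$. For $\Phi\in\mathcal A$, the averages of $x\mapsto\int\Phi\,dm_x$ over these cubes therefore differ by $o(1)$, uniformly as $l\to\infty$. By martingale convergence, $\int\Phi\,dm_x$ is almost everywhere constant.

**Part 2: a uniform estimate.** Let $I=I_1\times\dots\times I_k$ be a proper cube of level $n$. Let $f$ be bounded, $K_n$-fixed and supported on $\{x\in I\}$. Since $R_n\to1$ and $R_n$ preserves bounds, such functions span a dense subspace of $L^2(m)$. We claim that
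$$\varepsilon(\delta):=\sup_{|h|\le\delta}\big\|(f\circ h-f)\mathbf 1\{x\in I,\ hx\in I\}\big\|_*\longrightarrow0\quad\text{as }\delta\to0. \tag{3}$$

Suppose $|h|\le\delta<2^{-n}$ and $h$ permutes cells of level $l\ge n$. Take a level-$l$ cube $J\subset I$ with $hJ\subset I$. Compose $h$ on the left with the transpositions of $J_i$ and $hJ_i$, which belong to $K_n$. This gives $h'$ that fixes each $J_i$ pointwise, with $|h'|\le\delta$ and $f\circ h'=f\circ h$.

Put $I_i'=I_i\setminus\operatorname{supp}h'$. Elements of $K_n$ supported on $\bigcup I_i'$ commute with $h'$, and hence fix $f\circ h'-f$. They act ergodically on $\prod I_i'$, which contains $J$. The $L^2(m_x)$ norm of $f\circ h'-f$ is therefore constant on $\prod I_i'$, and at most
$$(2^{-n}-\delta)^{-k/2}\|f\circ h'-f\|_{L^2(m)} .$$
Continuity of the action proves (3).

**Part 3: $\mathcal A$ and $x$ generate.** By (3), if $g,g'\in\Gamma$ and $|g|,|g'|\le\delta$, then
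$$\big\|(f\circ g-f\circ g')\mathbf 1\{gx\in I,\ g'x\in I\}\big\|_*\le\varepsilon(2\delta). \tag{4}$$
For each proper cube $C$ of level $l\geq n$, choose $g_C\in\Gamma$ with $g_CC\subset I$ and $|g_C|\le2k2^{-l}$. Take $g_C=1$ if $C\subset I$.

By (4), the functions $\sum_C\mathbf 1\{x\in C\}\,f\circ g_C$ are Cauchy in $L^2(m_x)$ for almost every $x$. Their bounded limit $\hat f$ equals $f$ on $\{x\in I\}$ and satisfies
$$\big\|(\hat f-f\circ g)\mathbf 1\{gx\in I\}\big\|_*\le\varepsilon(2\delta)\qquad\text{for }|g|\le\delta .$$

Given $|h|\le\delta$, almost every $x$ admits $g$ with $|g|\le\delta$ and $ghx\in I$. Comparing both $\hat f\circ h$ and $\hat f$ with $f\circ g\circ h$ gives
$$\|\hat f\circ h-\hat f\|_*\le\varepsilon(2\delta)+\varepsilon(4\delta).$$
Thus $\hat f\in\mathcal A$.

**Part 4: conclusion.** By Part 3, there is a countable $\Gamma$-invariant family $(\Phi_i)$ in $\mathcal A$ that, together with $x$, generates the $\sigma$-algebra. Apply Part 1 to monomials in the $\Phi_i$. It shows that their joint law $m_0$ under $m_x$ does not depend on $x$.

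Hence $(x,(\Phi_i))$ is an equivariant isomorphism onto $(X^k\times\mathbb R^{\mathbb N},\lambda^k\otimes m_0)$. The action on $m_0$ is continuous, because $\Phi_i\circ\gamma\to\Phi_i$ locally in $m$-measure as $\gamma\to1$. ∎

### A.6 Proof of Lemma 4.1

Let $C$ be one of the cubes, and let $A$ be the union of its sides. Let $\mathcal F$ be generated by all variables
$$\xi_j\big(\sigma(\varphi\otimes\psi)\big),\qquad \varphi\in L^2(A^s),\quad \psi\in L^2\big((\overline X\setminus A)^{k_j-s}\big),\quad s\le r-1 .$$
Splitting each free variable between $A$ and $X\setminus A$ shows that $\mathcal D_{r-1}\subseteq\mathcal F$. Every other cube $C'$ in the family has a side disjoint from $A$, so $\zeta_r(C')$ is also $\mathcal F$-measurable.

Let $f$ be a bounded function of finitely many coordinates of $\zeta_r(C)$. These involve only $A$ and a bounded set $B\subset X'$. Choose a measure isomorphism $\overline X\to A\sqcup X'$ that fixes $A\sqcup B$ pointwise.

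This map preserves joint laws and leaves $f$ unchanged. It sends the generators of $\mathcal F$ to generators of some $\mathcal F'\subseteq\mathcal D_{r-1}$. Thus $\mathbb E[f\mid\mathcal F]$ and $\mathbb E[f\mid\mathcal F']$ have the same $L^2$ norm. Since $\mathcal F'\subseteq\mathcal D_{r-1}\subseteq\mathcal F$, both equal $\mathbb E[f\mid\mathcal D_{r-1}]$. So $\zeta_r(C)$ is conditionally independent of all the other values together. ∎

### A.7 Proof of Lemma 4.2

The measure $M(d\omega,dx)=\mathbb P(d\omega)\rho_\omega(dx)$ is $\Gamma$-invariant, and is finite when $x$ is restricted to a bounded set. Fix a coordinate $j$, and let $M_j$ be the restriction of $M$ to the invariant set $\{x_j\notin\Theta\}$.

Let $\gamma$ transpose two distinct cells $I,I'$ of one level. Let $\tau$ replace $x_j$ by $\gamma x_j$, leaving $\omega$ and the other coordinates unchanged. We show that $\tau$ preserves $M_j$.

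**Part 1: the new location is unoccupied.** Since the $x$-marginal of $M$ is absolutely continuous, $\gamma x_j\ne x_i$ almost everywhere for $i\ne j$. We claim that also $\gamma x_j\notin\Theta$ almost everywhere on $\{x_j\in I\cup I'\}$.

Take an integer $N$ with $I\cup I'\subset[0,N)$. Let $\Theta^N\subseteq\Theta$ be the finite set of locations of those Poisson points whose coordinates are all below $N$. Consider the event
$$\mathcal E=\{x\in[0,N)^r,\ |\Theta^N|\le K\}.$$

Fix a level-$l$ cell $J\subset I\cup I'$. Transposing $\gamma J$ with any level-$l$ cell of $[0,N)$ other than $J$ preserves $\mathcal E\cap\{x_j\in J\}$. On this set, the $N2^l-1$ translates of $x_j$ to the other cells therefore lie in $\Theta^N$ with equal $M$-measure. At most $K$ of them do so simultaneously. Summing over $J$,
$$M\big(\mathcal E,\ x_j\in I\cup I',\ \gamma x_j\in\Theta^N\big)\le\frac{K\,M(\mathcal E)}{N2^l-1}.$$
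Let $l\to\infty$, and then $K,N\to\infty$, to prove the claim.

**Part 2: small transpositions.** Let $g_l$ transpose the level-$l$ cells containing $x_j$ and $\gamma x_j$, with $g_l=1$ if $x_j\notin I\cup I'$. For large $l$, the map $T_l(\omega,x)=(g_l\omega,g_lx)$ preserves $M_j$. Indeed, on each set $\{x_j\in J\cup\gamma J\}$ it is one fixed element of $\Gamma$ preserving that set.

We claim that $T_l(\omega,x)\to\tau(\omega,x)$ in every coordinate, $M_j$-almost everywhere. For the $x$-coordinates, equality holds eventually by Part 1.

For a dyadic box $B$ and large $l$, the indicator of $g_lB$ minus that of $B$ is a signed sum of boundedly many boxes in a bounded set. Each of these boxes has a location side equal to one of the two shrinking cells. Since $x_j,\gamma x_j\notin\Theta$, they eventually contain no Poisson point.

On a bounded set, each $W_i$ with $i<r$ is a finite sum of white noises on axis-parallel subspaces whose frozen locations lie in $\Theta$. If the thin side is in a frozen direction, the box eventually misses that subspace. If it is in a free direction, the contribution tends to zero by local uniform continuity of the Brownian sheet. This proves the claim.

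**Part 3: conclusion.** Test against a bounded continuous function of finitely many coordinates of $\omega$, multiplied by the indicator of a box in $x$. Dominated convergence shows that $\tau$ preserves $M_j$.

There are only countably many $j$ and $\gamma$. So, almost surely, the restriction of $\rho_\omega$ to each flat is invariant under all transpositions of cells in each free coordinate. Being locally finite, it is a multiple of $\lambda_F$. ∎

### A.8 Proof of Theorem 4.1

We inductively construct a copy of $(\zeta_0,\dots,\zeta_r)$, evaluated on proper cubes, as an equivariant function of $U$ and the first $r$ levels of the tower. Each step retains the variables already constructed. The full sequence then has the law of $(\zeta_r)_{r\geq0}$, which proves the theorem.

The variable $\zeta_0$ can be taken to be a function of $U$. Suppose $\zeta_0,\dots,\zeta_{r-1}$ have been realized as equivariant functions of $\omega=(U,(\Pi_l,W_l)_{l<r})$. Let $\kappa_\omega$ be the conditional law of $\zeta_r$ given these values. Uniqueness of disintegration makes $\kappa_\omega$ equivariant. We must sample from it equivariantly.

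**Part 1: the conditional law.** Under $\kappa_\omega$, let $a(C)$ be the mean of $\zeta_r(C)$. Put $\zeta^\circ(C)=\zeta_r(C)-a(C)$, and let $\rho(C)$ be the second moment of $|\zeta^\circ(C)|$.

By Lemma 4.1, $\rho$ is additive under subdivision, and (2) gives $\mathbb E\rho(C)\le\lambda^r(C)$. On each proper cube, $\rho$ defines a measure on nested sequences of subcubes. The bound on its mean shows that sequences with empty intersection almost surely carry no mass. So $\rho$ extends to an equivariant random measure on $X^{(r)}$, and Lemma 4.2 gives $\rho=\sum_Fc_F\lambda_F$. In particular, all its atoms lie in $\Theta^r$.

By $L^2(\kappa_\omega)$-continuity, $\zeta^\circ$ extends to Borel subsets of each proper cube, with independent values on disjoint sets. We obtain the independent sum
$$\zeta^\circ(C)=\zeta^\circ(C\setminus\Theta^r)+\sum_{p\in C\cap\Theta^r}\zeta^\circ(\{p\}). \tag{5}$$
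Let $\vartheta_p$ be the law of $\zeta^\circ(\{p\})$.

Since $\rho$ is atomless off $\Theta^r$, (F2) applies to $\zeta^\circ(B\setminus\Theta^r)$. Its exponent $\Lambda_\theta(B)$ is additive in $B$ and satisfies $|\Lambda_\theta(B)|\le|\theta|^2\rho(B)/2$. Hence
$$|\theta|^2\rho+\operatorname{Re}\Lambda_\theta\qquad\text{and}\qquad|\theta|^2\rho+\operatorname{Im}\Lambda_\theta$$
are equivariant random measures to which Lemma 4.2 applies. Using a countable dense set of $\theta$, and then continuity in $\theta$, we get
$$\Lambda_\theta=\sum_F\psi_F(\theta)\lambda_F ,$$
where the sum is over flats with a free coordinate.

By (F2), each $\psi_F$ has unique characteristics $(\Sigma_F,L_F)$, and $\operatorname{tr}\Sigma_F+\int|z|^2dL_F=c_F$. The objects $a$, $\vartheta_p$, $\Sigma_F$ and $L_F$ are measurably and uniquely determined by $\kappa_\omega$ and $\Theta$, so they are equivariant.

**Part 2: the available noise.** Let $\mu$ be $\lambda$ plus counting measure on $\Theta$. On $X^{(r)}$ we have $\mu^{\otimes r}=\sum_F\lambda_F$.

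Almost surely, each $p\in\Theta$ occurs as a $V_0$-entry of exactly one point $b(p)$ of $\Pi_1,\dots,\Pi_{r-1}$, in a unique position $i(p)\le r$. For $x\notin\Theta$, put $b(x)=x\in V_0$ and $i(x)=1$.

Fix measure-preserving injections $\tau_\alpha:\mathbb R_+\to\mathbb R_+$ with disjoint ranges, indexed by $\alpha\in\{1,\dots,r\}^r$. The map
$$(x,t)\longmapsto\big(b(x_1),\dots,b(x_r),\ \tau_{(i(x_1),\dots,i(x_r))}(t)\big)$$
is an equivariant measure-preserving injection of $(X^r\times\mathbb R_+,\mu^{\otimes r}\otimes dt)$ into $(D_r,\nu_r)$. Pull back $\Pi_r$ and $W_r$ through it. Given $\omega$, we obtain a Poisson process $\Pi$ and an independent white noise $W$, both with intensity $\mu^{\otimes r}\otimes dt$. Write $\widetilde\Pi$ for the compensated process.

**Part 3: sampling.** For $p\in\Theta^r\cap X^{(r)}$, let $t_p$ be the first point of $\Pi$ on $\{p\}\times\mathbb R_+$. Call $p$ *selected* if $t_p=\min_\sigma t_{\sigma p}$. Each $\mathfrak S_r$-orbit has one selected point. For that point, $r!\,t_p$ is standard exponential and independent of which point is selected.

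Let $F(x)$ be the flat containing $x$, and let $(e_i)$ be the standard basis of $\ell^2$. With the maps of (F3), define
$$\begin{aligned}\chi(C)={}&\int_{(C\setminus\Theta^r)\times\mathbb R_+}(\Sigma_{F(x)}/r!)^{1/2}e_{\lceil t\rceil}\,dW+\int_{(C\setminus\Theta^r)\times\mathbb R_+}z(L_{F(x)}/r!,t)\,d\widetilde\Pi\\&+\sum_{p\in C\cap\Theta^r\text{ selected}}q(\vartheta_p,r!\,t_p).\end{aligned}$$
Given $\omega$, all three terms converge in $L^2$, because $\rho(C)<\infty$. Finally, set
$$\widetilde\zeta(C)=a(C)+\sum_{\sigma\in\mathfrak S_r}\sigma^{-1}\chi(\sigma C).$$
Every ingredient is equivariant, so $\widetilde\zeta$ is equivariant.

It remains to identify its law given $\omega$. The integral terms for different $\sigma$ are independent. By (2), their total exponent is
$$\frac1{r!}\sum_\sigma\Lambda_{\sigma\theta}(\sigma C)=\Lambda_\theta(C).$$
Each $p\in C\cap\Theta^r$ contributes exactly one further independent term, whose law is $\sigma^{-1}\vartheta_{\sigma p}=\vartheta_p$. By (5), $\widetilde\zeta(C)$ has the required marginal law.

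Also, $\widetilde\zeta$ is additive, satisfies $\widetilde\zeta(\sigma C)=\sigma\widetilde\zeta(C)$, and has independent values on inequivalent cubes of one level. These properties and the marginals determine the joint law. By Lemma 4.1, that law is $\kappa_\omega$. ∎

### A.9 Proof of Theorem 4.2

**Part 1: ergodicity.** Every point of $D_r$ has at least one location. By induction on $r$, the parts of the tower with all locations in $[0,N)$ and with all locations in $[N,2N)$ are independent. An element of $\Gamma$ exchanges them. Approximating an invariant event by events of the first kind shows that it is independent of itself. So $\Omega$ is ergodic.

Now let $f(x,\omega)$ be bounded and invariant on $X^k\times\Omega$. Let $f_l(x,\cdot)$ be its average over the level-$l$ cube containing $x$. For almost every $x$, this converges to $f(x,\cdot)$ in $L^2(\mathbb P)$.

For almost every pair $x,x'$ and large $l$, we have $f_l(x,\cdot)=f_l(x',\cdot)\circ h_l$ with $|h_l|\le2k2^{-l}$. Since $h_l\to1$, it follows that $f(x,\cdot)=f(x',\cdot)$. Thus $f$ depends only on $\omega$, and is constant.

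**Part 2: existence.** Let $Y$ be ergodic of rank $k$. Theorems 3.1, 3.2 and 4.1 give a factor map
$$\Phi:[0,1]\times X^k\times\Omega\to(Y,m').$$
Let $m_u$ be the image of $\lambda^k\otimes\mathbb P$ under $\Phi(u,\cdot)$.

For each Borel set $T\subseteq[0,1]$, the measure $\int_Tm_u\,du$ is invariant and at most $m'$. By ergodicity it is a multiple of $m'$. Testing on a countable generating ring of finite-measure sets gives $m_u=c(u)m'$, with $0<c(u)<\infty$, for almost every $u$. For almost every $u$, the map $\Phi(u,\cdot)$ is also equivariant, and is then the required factor map. Its image measure is finite exactly when $k=0$.

**Part 3: uniqueness.** Suppose $Y$ is a factor of $X^j\times\Omega$, so that $L^2(Y)$ is a subrepresentation of $L^2(X^j\times\Omega)$. Intertwiners commute with every $E_A$, and hence with every $Q^i$.

A $G_A$-fixed function in $L^2(X^j\times\Omega)$ vanishes off $A^j\times\Omega$, because $X\setminus A$ has infinite measure. Hence $Q^{j-1}=0$ on this space, and $k\ge j$.

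Integration over $\Omega$ is an intertwiner into $L^2(X^j)$, and it does not annihilate the nonzero nonnegative elements of $L^2(Y)$. On $L^2(X^j)$, $E_A$ is multiplication by the indicator of $A^j$, so $Q^j=1$ there. Thus $Q^j\ne0$ on $L^2(Y)$, and $k\le j$. ∎

### A.10 Proof of Corollary 5.1

Continuity in probability is uniform on compact sets, so the increments of $Z$ satisfy the continuity hypothesis of Lemma 2.1. If they are jointly exchangeable, their law is a probability-preserving action of $G$, and Theorem 4.1 applies. The converse follows from the invariance of $\mathbb P$. ∎

## References

Aldous, D. J. (1981). Representations for partially exchangeable arrays of random variables. *J. Multivariate Anal.* 11, 581–598.

Avraham-Re'em, N. and Roy, E. (2024). Poissonian actions of Polish groups. arXiv:2403.19567.

Bühlmann, H. (1960). Austauschbare stochastische Variabeln und ihre Grenzwertsätze. *Univ. Calif. Publ. Statist.* 3, 1–35.

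Hoareau, F. and Le Maître, F. (2024). Spatial models for boolean actions in the infinite measure-preserving setup. arXiv:2406.02401.

Hoover, D. N. (1979). Relations on probability spaces and arrays of random variables. Preprint, Institute for Advanced Study.

Kallenberg, O. (1990). Exchangeable random measures in the plane. *J. Theoret. Probab.* 3, 81–136.

Kallenberg, O. (1995). Random arrays and functionals with multivariate rotational symmetries. *Probab. Theory Related Fields* 103, 91–141.

Kallenberg, O. (2002). *Foundations of Modern Probability*, 2nd ed. Springer.

Kallenberg, O. (2005). *Probabilistic Symmetries and Invariance Principles*. Springer.

Neretin, Yu. A. (1992). Categories of bistochastic measures, and representations of some infinite-dimensional groups. *Mat. Sb.* 183.

Neretin, Yu. A. (1996). *Categories of Symmetries and Infinite-Dimensional Groups*. Oxford University Press.

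Nessonov, N. (2020). A nonsingular action of the full symmetric group admits an equivalent invariant measure. *Zh. Mat. Fiz. Anal. Geom.* 16. arXiv:1811.05802.

Parthasarathy, K. R. (1967). *Probability Measures on Metric Spaces*. Academic Press.

Tsankov, T. (2024). Non-singular and probability measure-preserving actions of infinite permutation groups. arXiv:2411.04716.

Tsirelson, B. (2004). Nonclassical stochastic flows and continuous products. *Probab. Surv.* 1, 173–298.

Veitch, V. and Roy, D. M. (2015). The class of random graphs arising from exchangeable random measures. arXiv:1512.03099.
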